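\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Typ}{Typ}
\DeclareMathOperator{\dR}{dR}
\DeclareMathOperator{\ad}{ad}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
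\newcommand{\n}{\mathfrak{n}}
\newcommand{\x}{\mathfrak{x}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}
\title{Finite length and irreducibility in the Drinfeld tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\mathbb{Q}_p$. We show that the locally analytic representations of $\GL_n(F)$ arising from homogeneous vector bundles on the coverings of Drinfeld's symmetric space have finite length. The functions attached to an irreducible representation $\rho$ of the division algebra form a module with a simple socle, which determines $\rho$. For $n=2$ and $n=3$, this module is simple exactly when $\rho$ is not a character.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$, with valuation ring $\O_F$, uniformizer $\pi$ and residue field of order $q$. Let $K$ be a finite extension of $\breve F$, the completed maximal unramified extension of $F$. Fix $n\geq 2$, put $d=n-1$ and $G=\GL_n(F)$, and let $D$ be the central division algebra over $F$ of invariant $1/n$.

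The modules studied in this paper are built from the following data.
\begin{enumerate}[(i)]
\item Drinfeld's space $\Omega\subseteq\PP^d_K$, the complement of all $F$-rational hyperplanes.
\item A finite-dimensional smooth $K$-representation $\rho$ of $D^\times$. We assume that $\rho$ has finite image, which for absolutely irreducible $\rho$ can be arranged by a twist after enlarging $K$. The Drinfeld tower attaches to $\rho$ a $G$-equivariant vector bundle with connection $\V_\rho$ on $\Omega$.
\item A $\GL_n$-equivariant algebraic vector bundle $\W$ on $\PP^d_K$.
\end{enumerate}
The Fr\'echet space $M(\rho,\W)=\Gamma(\Omega,\V_\rho\otimes\W)$ is a module over the algebra $D(G,K)$ of locally $F$-analytic distributions. We write $M(\rho)=M(\rho,\O)$. The words `length', `simple' and `socle' refer to closed $G$-stable subspaces.

Our main results are as follows.

\begin{thm}\label{Main1}
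For all $n$, $F$, $\rho$ and $\W$, the module $M(\rho,\W)$ is coadmissible of finite length. If it is non-zero, it has dimension $n-1$.
\end{thm}

\begin{thm}\label{Main2}
Let $\rho$ be absolutely irreducible.
\begin{enumerate}[(i)]
\item The socle of $M(\rho)$ is simple, and it determines $\rho$ up to isomorphism.
\item If $n=2$ or $n=3$, then $M(\rho)$ is simple if and only if $\dim\rho>1$.
\end{enumerate}
\end{thm}

Dually, Theorem \ref{Main2}.(i) injects these representations $\rho$ into the set of topologically irreducible admissible locally analytic representations of $\GL_n(F)$.

Dimension is meant in the sense of \cite[section 8]{ST}. It rests on the Auslander regularity of the Banach completions of the distribution algebra, for which see \cite{AW1} and, over arbitrary complete fields, Bode's paper \cite{Bode}. Dimension theory and Bernstein's inequality can bound the length of a module at one radius of convergence. A coadmissible module involves infinitely many radii, however, and new constituents could appear at each of them. The main point of Theorem \ref{Main1} is that in the Drinfeld tower they do not.

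The following cases were known. For trivial $\rho$, the structure of $M(\rho,\W)$ was described by Orlik \cite{Orlik}, see also \cite{OS}. For $\GL_2(\mathbb{Q}_p)$, admissibility and irreducibility come from the $p$-adic Langlands correspondence, through work of Dospinescu--Le Bras \cite{DLB} and Colmez \cite{Colmez}. For $\GL_2(F)$, Patel--Schmidt--Strauch \cite{PSS} addressed admissibility for the first covering, Ardakov--Wadsley \cite{AW2} proved finite length and irreducibility for the first covering, and Qiu--Su \cite{QS} proved admissibility for all coverings by global methods. For general $n$, Taylor \cite{Taylor} proved that $\V_\rho$ is irreducible as an equivariant connection and pointed to the corresponding problem for global sections. Li--Su--Wu \cite{LSW} resolved the dual representations by compact inductions. To our knowledge, finite length and irreducibility beyond the first covering are new already for $n=2$ and $F\neq\mathbb{Q}_p$.

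For $n\geq4$ our result on irreducibility is only a criterion. We prove that $M(\rho)$ is simple whenever $\rho$ does not occur in the de Rham cohomology of the boundary (Definition \ref{cuspdef} and Theorem \ref{cuspsimple}). We expect this condition to hold whenever the Jacquet--Langlands transfer of $\rho$ is supercuspidal, but we verify it only for $n\leq3$.

We now outline the proofs, which are purely local. Near a rational subspace of $\PP^d$, the quotient of the tower by a unipotent radical is defined over $\overline{\mathbb{F}}_p$. It is therefore swept out by annuli in Fargues--Fontaine curves, and the de Rham cohomology of such an annulus does not depend on its radii. The $\ell$-adic model for this step is \cite[sections IV.5 and V.4]{FS}. It yields coadmissibility, and later it excludes quotients supported on the boundary.

Finite length needs a second idea. Write $P_k$ for the completion of a coadmissible module $P$ at the $k$th radius.

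\begin{thm}\label{depth}
There is an integer $k_1$, depending on $\rho$ and $\W$, such that $P_{k_1}\neq0$ for every non-zero closed $G$-subquotient $P$ of $M(\rho,\W)$.
\end{thm}

This is a locally analytic version of the arguments of Howe \cite{Howe} and Moy--Prasad \cite{MP} on the depth of smooth representations. Characters of congruence subgroups are replaced by Laurent localizations of a Banach algebra which is commutative modulo a high power of $p$.

The sections are arranged as follows.

In section 2, we fix notation and discuss Serre duality with Banach coefficients.

In section 3, we construct a de Rham complex which makes sense on perfectoid spaces, and compute it for annuli. It is an elementary substitute for the analytic de Rham stack of \cite{ABLRS} and the motives of \cite{Scholze}, compare also \cite{DRC}.

In section 4, we prove a vanishing theorem near the boundary of $\Omega$, and in section 5 we deduce coadmissibility.

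In section 6, we prove Theorems \ref{depth} and \ref{Main1}, using two dimension estimates from the appendix.

In section 7, we prove Theorem \ref{Main2}.

\section{Background on the Drinfeld tower}
\subsection{Distribution algebras}
Let $\varpi$ be a uniformizer of $K$ and $\kappa=\overline{\mathbb{F}}_p$ its residue field. Put $G_0=\SL_n(\O_F)$, $\g=\mathfrak{sl}_n(F)$ and $\g_0=\mathfrak{sl}_n(\O_F)$. Let $H_k\subseteq G_0$ be the kernel of reduction modulo $p^k$.

For $k\geq1$, let $U_k^\circ$ be the $p$-adic completion of $U(p^k\g_0\otimes_{\O_F}\O_K)$, and put $U_k=U_k^\circ[1/p]$. The ring $U_k^\circ/\varpi$ is a polynomial ring over $\kappa$. Let $c_p=1$ for odd $p$ and $c_2=2$. The exponential series embeds $H_{k+c_p}$ in $(U_k^\circ)^\times$, and we let $A_k$ be the resulting crossed product of $U_k$ with $G_0/H_{k+c_p}$. Then $D(G_0,K)=\varprojlim A_k$ is a Fr\'echet--Stein presentation, see \cite[sections 6.2 and 6.5]{Ardakov} and \cite[subsection 5.3]{Bode}.

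If $P$ is coadmissible, then $P_k=A_k\otimes_{D(G_0,K)}P$ is finitely generated over $U_k$ and depends exactly on $P$. The map $P\to P_k$ has dense image and is universal among continuous $H_{k+c_p}$-equivariant maps to Banach $U_k$-modules. Closed submodules of $P$ are coadmissible \cite[section 3]{ST}. We always norm a Banach $U_k$-module so that $U_k^\circ$ acts contractively.

Let $Q$ be a finitely generated $U_k$-module and $Q^\circ$ a finitely generated $U_k^\circ$-lattice. The Krull dimension of $Q^\circ/\varpi$ equals $\dim\g$ minus the grade of $Q$ \cite[Theorem 3.3]{AW1}. We denote it by $\dim Q$, and $\dim P=\max_k\dim P_k$. For modules with $\dim Q\leq d$, the sum of the lengths of $Q^\circ/\varpi$ along the $d$-dimensional components of its support is independent of $Q^\circ$ and additive in exact sequences. We call it the multiplicity of $Q$.

An \textbf{analytic representation} of a compact open subgroup $H\subseteq G_0$ is a Banach representation with an $F$-linear action of $\g$ by bounded operators, such that elements close to $1$ act by the exponential series. It is a $U_k$-module for all large $k$.

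\subsection{The tower}
We regard rigid spaces as Berkovich spaces. Points of $\PP^d$ are row vectors $z$, with $G$ acting on the right, and $\|z\|=\max|z_i|$. For $1\leq a\leq n$ put
\[
\mu_a(z)=\min_\Lambda\,\max_{e\in\Lambda}|ze|/\|z\|,
\]
where $\Lambda$ runs through the direct summands of $\O_F^n$ of rank $n-a+1$. These functions are continuous and $G_0$-invariant. We have $1=\mu_1\geq\dots\geq\mu_n$ and $\Omega=\{\mu_n>0\}$. The set $\Omega_m=\{\mu_n\geq|\pi|^m\}$ is an affinoid, whose algebra is topologically generated by finitely many functions $\pi^mze/ze'$ with $e,e'$ primitive. We write $\Omega^{(a)}$ for Drinfeld's space in $\PP^{a-1}$.

Let $S$ be a perfectoid space over $\breve F$, viewed as a divisor in the Fargues--Fontaine curve of $S^\flat$ for the field $F$. A point $z\in\PP^d(S)$ is a line bundle quotient of $\O_S^n$. Let $\E_z$ be the kernel of the map from $\O^n$ on the curve to this quotient. Then $z$ lies in $\Omega$ if and only if $\E_z\cong\O(-1/n)$ at all geometric points. Up to the usual choices of convention, the $D^\times$-torsor $\widetilde\Omega\to\Omega$ of isomorphisms $\iota:\O(-1/n)\to\E_z$ is the Drinfeld tower at infinite level, see \cite[section 7.2]{SW1} and \cite[Lectures 23 and 24]{SW2}. The bundle $\V_\rho$ is associated with this torsor.

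For $h\geq1$, the sections of $\O(1/h)$ are represented by $\DD=\mathrm{Spd}\,\kappa[[t^{1/p^\infty}]]$, the universal cover of a one-dimensional formal $\O_F$-module of height $h$ \cite[section II.2]{FS}. So a section $t$ has an absolute value $|t|<1$ at each point of rank one. An automorphism $\gamma$ of $\O(1/h)$ multiplies $\log|t|$ by $q^{v(\mathrm{Nrd}\,\gamma)}$. In particular, $\det\iota$ is a section of $\O(1)$, and $|\det\iota|$ is locally constant on $\widetilde\Omega$. Fixing its value, in the same way for all $n$, gives an $\O_D^\times$-torsor $\Omega_\infty\to\Omega$ which is stable under $\SL_n(F)$.

Every Harder--Narasimhan piece of a subbundle of $\O(-1/n)$ has negative degree. So a subbundle of rank $h$ and degree $-1$ is geometrically isomorphic to $\O(-1/h)$. Likewise, a quotient bundle of rank less than $n$ has non-negative slopes.

From now on we write $\F=\V_\rho\otimes\W$, $M=\F(\Omega)$ and $\L=\F^\vee\otimes\omega_\Omega$. If $U\subseteq\Omega$ is an affinoid, its stabilizer in $G_0$ is open and $\F(U)$ is an analytic representation of it. Indeed, the action on a finite level of the tower is continuous, so elements near $1$ have logarithms. These are derivations, and they are determined by their restrictions to $\O(U)$.

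For Theorem \ref{Main1} we may assume that $\W$ is irreducible, as $\Omega$ is Stein. Then the centre of $U(\g)$ and an open subgroup of the centre of $G$ act on $M$ by characters. It is therefore enough to prove coadmissibility over $D(G_0,K)$.

\subsection{Cohomology with Banach coefficients}
Let $E$ be a Banach space. The sheaf $\L\hot E$ is acyclic on affinoids. Let $U\subseteq\Omega$ be open, and choose a locally finite family of affinoids in $U$ whose interiors cover $U$. Then $H^*_c(U,\L\hot E)$ is computed by the finitely supported \v{C}ech cochains. These form a complex of countable direct sums of Banach spaces. Throughout, $\Hom$ means continuous maps.

\begin{lem}\label{Serre}
If $U$ is Stein, then $H^i_c(U,\L\hot E)=0$ for $i\neq d$, and $H^d_c(U,\L\hot E)=\Hom(\F(U),E)$. This is compatible with open inclusions and with the action of $G$.
\end{lem}
\begin{proof}
For $E=K$ this is Serre duality \cite{vdP}, \cite{Beyer}. It gives exact sequences of countable inductive limits of Banach spaces. By Baire's theorem and the open mapping theorem, the cocycles in one Banach step lift boundedly to a single later step. Hence null families lift to null families. Since $K$ is discretely valued, $E$ is isomorphic to a space of null families, and the lemma follows.
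\end{proof}

Suppose that $E$ is an analytic representation of $H$, and let $\mathfrak h\subseteq\g$ be a subalgebra. Let $\C(\mathfrak h,E)=\Hom_F(\wedge^\bullet\mathfrak h,\L\hot E)$ be the Chevalley--Eilenberg complex of sheaves. For Stein $U$, Lemma \ref{Serre} gives
\begin{equation}\label{homclass}
H^d_c(U,\C(\mathfrak h,E))=\Hom_{\mathfrak h}(\F(U),E).
\end{equation}

\begin{lem}\label{smooth}
The group $H$ acts smoothly on the cohomology of $\C(\g,E)(U)$ for every $H$-stable affinoid $U$, and on $H^*_c(U,\C(\g,E))$ for every $H$-stable open $U$.
\end{lem}
\begin{proof}
On an affinoid, $\x\in\g$ acts by $[\mathrm{d},\iota_\x]$. For small $\x$, the operator $\exp(\x)-1$ is the product of this with the convergent series $(e^\x-1)/\x$, so it is null-homotopic. For open $U$, use an $H$-stable covering. A finitely supported cocycle involves only finitely many affinoids, and the same homotopy applies.
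\end{proof}

\section{De Rham cohomology of valued spaces}
In this section we fix an open subset $X$ of an affine space over $K$ and a Banach space $E$. Smooth spaces are assumed to have no boundary.

\subsection{Construction}
If $Y$ is smooth over $X$ and $y\in Y$, let $\dR(Y,y)$ be the stalk at $y$ of $\Omega^\bullet_{Y/X}\hot E$. Let $L$ be a complete valued field with an $L$-point of $X$. An \textbf{$L$-germ} is a germ $(Y,y)$ together with a lift of this point to $Y$ having image $y$. A cofiltered system of $L$-germs $(Y_j,y_j)$ is \textbf{dense} if $\bigcup\H(y_j)$ is dense in $L$.

\begin{lem}\label{dense}
A morphism between dense systems induces a quasi-isomorphism on $\varinjlim\dR(Y_j,y_j)$.
\end{lem}
\begin{proof}
We claim that $\varinjlim\dR(Y_j)\to\varinjlim\dR(Y_j\times_XY')$ is a quasi-isomorphism for every dense system $(Y_j)$ and every $L$-germ $Y'$. This suffices. Both projections from a product of two dense systems are then quasi-isomorphisms, and a morphism is the composite of its graph, which is a section of one projection, with the other projection.

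First let $Y'=\mathbb{A}^1_X$, with coordinate $t$ and point $c\in L$. Consider the neighbourhoods $\{|t-f|\leq\delta\}\subseteq U\times\mathbb{A}^1$, where $U$ is an affinoid neighbourhood of some $y_j$, $f\in\O(U)$ and $\delta>|f(y_j)-c|$. By density, their inverse limit is a single point. By compactness, they are cofinal among all neighbourhoods in the system. After shrinking $\delta$ slightly, termwise integration makes a closed form cohomologous to its pullback along the section $t=f$. This gives surjectivity on cohomology, and the same section gives injectivity. The case $Y'=\mathbb{A}^r_X$ follows by induction.

In general $Y'$ is \'etale over some $\mathbb{A}^r_X$. By density and Krasner's lemma, the \'etale map $Y_j\times Y'\to Y_j\times\mathbb{A}^r$ has trivial residue extension at the marked point for large $j$. It is then a local isomorphism by \cite[Theorem 3.4.1]{Berkovich}.
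\end{proof}

The cohomology $\HH(L)$ of $\varinjlim\dR(Y_j)$ is thus independent of the dense system, and it is functorial in $L$.

\begin{lem}\label{Galois}
If $L'/L$ is finite Galois with group $\Delta$, then $\HH(L)=\HH(L')^\Delta$.
\end{lem}
\begin{proof}
For large $j$, the extension descends to a $\Delta$-extension of $\H(y_j)$, hence to a finite \'etale $\Delta$-covering $Y_j'$ of the germ $Y_j$. The system $(Y_j')$ is dense for $L'$, and $\dR(Y_j')^\Delta=\dR(Y_j)$.
\end{proof}

A \textbf{valued space} is a locally compact Hausdorff space $Z$ with a sheaf of $K$-algebras, a continuously varying multiplicative seminorm on each stalk, and a morphism to $X$. It has completed residue fields $\H(z)$. Our examples are locally closed subsets of smooth $X$-spaces, and of the Berkovich spaces of perfectoid spaces in which each point has an affinoid neighbourhood.

A finite set $I$ of sections over an open subset $U\subseteq Z$ defines a map $\phi_I:U\to\mathbb{A}^I_X$. Let $\R_Z$ be the complex of sheaves associated with
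\[
U\mapsto\varinjlim_I\Gamma\bigl(U,\phi_I^{-1}(\Omega^\bullet_{\mathbb{A}^I_X/X}\hot E)\bigr).
\]
It is functorial in $Z$, and its stalk at $z$ has cohomology $\HH(\H(z))$. We put $\HH_c(Z)=H^*_c(Z,\R_Z)$.

We call $Z$ a \textbf{limit} of a system $(Z_i)$ with proper transition maps if $Z=\varprojlim Z_i$ topologically and the residue fields of the $Z_i$ have dense union in those of $Z$. In our examples the second condition holds whenever the limit holds for the associated diamonds, by the Ax--Sen--Tate theorem. A \textbf{Galois covering} is a quotient map by a finite group whose residue extensions are Galois, with the stabilizers as Galois groups.

\begin{prop}\label{formal}
\leavevmode
\begin{enumerate}[(i)]
\item If $Z$ is a locally closed subset of a smooth $X$-space $Y$, pullback of forms is a quasi-isomorphism $\R_Z\to(\Omega^\bullet_{Y/X}\hot E)|_Z$.
\item If $Z$ is a limit of $(Z_i)$, then $\HH_c(Z)=\varinjlim\HH_c(Z_i)$.
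\item If $Z'$ is a limit of Galois coverings of $Z$, with profinite group $\Gamma$, then $\HH_c(Z')$ is a smooth representation of $\Gamma$ with invariants $\HH_c(Z)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is Lemma \ref{dense} on stalks. By the same lemma, the colimit of the inverse images of the $\R_{Z_i}$ is quasi-isomorphic to $\R_Z$. Cohomology with compact support commutes with such limits, which gives (ii). Part (iii) follows from (ii) and Lemma \ref{Galois}.
\end{proof}

\subsection{Annuli in Fargues--Fontaine curves}
Let $x\in X$ and let $C$ be a completed algebraic closure of $\H(x)$. For a perfectoid field $L$ over $\kappa$, let $Y_L$ be the untilt over $C$ of $\Spa L\times_\kappa\Spa C^\flat$. Its points of rank one are the multiplicative seminorms on $W(\O_L)\hot_{W(\kappa)}\O_C$ which extend the norm of $C$ and satisfy $|[f]|=|f|_L^s$ for all $f\in\O_L$ and some $s\in(0,\infty)$. The map $s:Y_L\to(0,\infty)$ is proper.

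\begin{prop}\label{annuli}
If $J=(0,r]$ or $J=[r,\infty)$, then $\HH_c(s^{-1}J)=0$.
\end{prop}
\begin{proof}
By Proposition \ref{formal}.(iii), we may assume that $L$ is algebraically closed. It suffices to show that restriction $\HH_c(s^{-1}I)\to\HH_c(s^{-1}I')$ is bijective for compact intervals $I'\subseteq I$, where $I'$ may be a point.

By a chart we mean a smooth $\kappa$-subalgebra $R\subseteq\O_L$ with \'etale coordinates $t_1,\dots,t_h$ and an integer $e\geq1$ such that $0<|t_i|_L<1$ for $i\leq e$. Given finitely many non-zero $f\in\O_L$, there is a chart in which each $f$ is a unit times a monomial in $t_1,\dots,t_e$. To see this, apply \cite[Theorem 4.1]{deJong} to the algebra generated by these elements and a pseudo-uniformizer, and to the divisor of their product. Then embed the function field of the alteration in $L$ and localize near the centre of the valuation. So the charts form a directed system, where $R\leq R'$ if $R\subseteq R'$ and $t_1,\dots,t_e$ are units times monomials in the chart $R'$.

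Let $Y_{R,I}$ be the subset of the Berkovich spectrum of $(W(R^{\mathrm{perf}})\hot\O_C)[1/p]$ on which $|[t_i]|=|t_i|_L^s$ for all $i\leq e$ and some $s\in I$. Then $s^{-1}I$ is a limit of the $Y_{R,I}$. So it suffices to treat a single $Y_{R,I}$.

This space depends only on the $(t_1,\dots,t_e)$-adic completion of $R$. We may therefore replace $R$ by $R_0[t_1,\dots,t_e]$, where $R_0=R/(t_1,\dots,t_e)$. Lift $R_0$ to an \'etale $W(\kappa)[t_{e+1},\dots,t_h]$-algebra, and adjoin $p^j$th roots of all the $t_i$. As $j$ grows, and as $(X',x')$ runs through the \'etale neighbourhoods of the geometric point $C$, this exhibits $Y_{R,I}$ as a limit of compact sets
\[
\{x'\}\times Z_0\times\mathrm{trop}^{-1}(\ell_I)\subseteq X'\times Y_0\times\mathbb{G}_m^e .
\]
Here $Z_0$ is an affinoid in a smooth space $Y_0$, both independent of $I$, and $\ell_I\subseteq\mathbb{R}^e$ is a line segment.

Such a set has a basis of neighbourhoods which are products of an affinoid in $X'\times Y_0$ with the preimage of a polytope. Expand forms as Laurent series in the coordinates $u_i$ of $\mathbb{G}_m^e$, using the basis $\mathrm{d}\log u_i$. The subcomplex of exponent $0$ does not depend on $I$. On terms of exponent $\alpha\neq0$, contract with $\alpha_i^{-1}u_i\partial/\partial u_i$, where $i$ is the first index with $\alpha_i\neq0$. The factors $|\alpha_i|^{-1}$ grow at most linearly, so this homotopy converges after shrinking the polytope. Hence the complementary subcomplex is acyclic in the colimit, and Proposition \ref{formal} finishes the proof.
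\end{proof}

\section{Vanishing near the boundary}
Fix $1\leq a\leq d$ and put $b=n-a$. Write points of $\Omega$ as $z=(x,y)$, with $x\in\Omega^{(a)}$ normalized by $x_1=1$ and $y\in\mathbb{A}^b$. The unipotent group $N=\mathrm{Mat}_{a\times b}(F)$ acts by $y\mapsto y+x\nu$ for $\nu\in N$. Let $\n$ be its Lie algebra and $N_m=N\cap H_m$. We apply section 3 to open subsets $X\subseteq\Omega^{(a)}$.

\subsection{The quotient by the unipotent radical}
Let $T$ be the sheaf on perfectoid spaces over $\kappa$ which classifies exact sequences
\[
0\to\O(-1/a)\to\O(-1/n)\to\O^b\to0
\]
whose determinant, an automorphism of $\O(-1)$, lies in $\O_F^\times$. The surjections $\O(-1/n)\to\O^b$ form an open subspace $T_0\subseteq\DD^b$, on which the first coordinate does not vanish. Their kernels are geometrically isomorphic to $\O(-1/a)$. So $T$ is a perfectoid space, pro-finite \'etale over an open subset of a perfectoid open polydisc over $\kappa((t^{1/p^\infty}))$.

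Let $x$ and $C$ be as in subsection 3.2, and lift this geometric point to $\Omega_\infty^{(a)}$. Let $\Omega_{\infty,C}$ be the fibre of $\Omega_\infty\to\Omega^{(a)}$, and let $T_C$ be the untilt of $T\times_\kappa\Spa C^\flat$.

\begin{lem}\label{torsor}
The space $\Omega_{\infty,C}$ is an $N$-torsor over $T_C$, equivariantly for $\O_D^\times$.
\end{lem}
\begin{proof}
For $z=(x,y)$ there is an exact sequence $0\to\E_x\to\E_z\to\O^b\to0$. The trivializations of $\E_x$ and $\E_z$ turn it into a point of $T$. Conversely, push out a point of $T$ along $\O(-1/a)\cong\E_x\subseteq\O^a$. The splittings of the resulting extension of $\O^b$ by $\O^a$ form a pro-\'etale $N$-torsor. A splitting is the same as a point $(x,y)$ with a trivialization of $\E_z$ inducing the given sequence.
\end{proof}

The fibre of $T_C\to T$ over a point with residue field $L$ is $Y_L$. Put $\mathrm{dist}(z)=\inf_{\nu\in N}\|y+x\nu\|$.

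\begin{lem}\label{radius}
There is a continuous $N$-invariant function $\lambda:\Omega\to(0,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item Over a compact subset of $\Omega^{(a)}$, the function $\lambda$ is bounded above and below by constant multiples of a positive power of $\mathrm{dist}$.
\item On each fibre $Y_L$ of $T_C\to T$, it is a constant multiple of $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $b=1$. Given $\iota:\O(-1/n)\cong\E_z\subseteq\O^n$, let $t$ be its last component, a non-zero section of $\O(1/n)$. Put
\[
\lambda=\log|t|\,/\log|\det\iota|.
\]
This is invariant under $D^\times$ and $N$, so it is a continuous function on $\Omega$. Replacing $y$ by $\pi y$ divides both $t$ and $\det\iota$ by $\pi$, so it multiplies $\lambda$ by $q^{-a}$. Over a compact subset of $\Omega^{(a)}$, the group $N\rtimes\pi^{\mathbb{Z}}$ acts cocompactly, which proves (i).

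In general put $\lambda(x,y)=\max_j\lambda(x,y_j)$, where $(x,y_j)\in\Omega^{(a+1)}$. Then (i) persists. For (ii) we may assume that $L$ is algebraically closed. The bundle $\E_{(x,y_j)}$ is the preimage of the $j$th summand of $\O^b$ in the exact sequence, so we can trivialize it over $L$. Then $t$ is an element of $L$, and $|t|=|t|_L^s$ on $Y_L$. The section $\det\iota$ is an $F^\times$-multiple of the determinant of the chosen trivialization of $\E_x$, so its absolute value is constant on $Y_L$.
\end{proof}

By Proposition \ref{annuli} and proper base change along $T_C\to T$, we obtain for every $\eta>0$
\begin{equation}\label{halfline}
\HH_c(T_C\cap\{\lambda\leq\eta\})=0,\qquad\HH_c(T_C\cap\{\lambda<\eta\})=\HH_c(T_C).
\end{equation}
The second equality expresses the vanishing for $\{\lambda\geq\eta\}$.

\begin{defn}\label{cuspdef}
We call $\rho$ \textbf{cuspidal} if $\Hom_{\O_D^\times}(\rho,\HH_c(T_C))=0$ for all $1\leq a\leq d$, all $x\in\Omega^{(a)}$ and all Banach spaces $E$.
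\end{defn}

\subsection{The vanishing theorem}
Call a $\mathbb{Q}[N_m]$-module \textbf{null} if its localization at the augmentation ideal is zero. Null modules are stable under subquotients, extensions and filtered colimits, and they have no non-zero invariants. A smooth representation without non-zero invariants is null, since each vector is killed by an average over finitely many group elements.

Let $X\subseteq\Omega^{(a)}$ be open and relatively compact. Given $m$ and $\epsilon>0$, put
\[
S(\epsilon)=\{(x,y)\in\Omega:\ x\in X,\ \|y+x\nu\|\leq\epsilon\|x\|\text{ for some }\nu\in N_m\}.
\]
For small $\epsilon$, the translates of $S(\epsilon)$ by $N/N_m$ form a locally finite family of disjoint closed subsets of the preimage of $X$.

\begin{thm}\label{vanishing}
Let $m$ be large in terms of $X$ and $k$, and let $\epsilon$ be small in terms of $m$. There are $\epsilon'>0$ and $N_m$-stable sets $S(\epsilon')\subseteq O\subseteq Z\subseteq S(\epsilon)$, with $O$ open in $\Omega$ and $Z$ closed in $S(\epsilon)$, such that for every Banach $U_k$-module $E$ the following hold.
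\begin{enumerate}[(i)]
\item $H^*_c(Z,\C(\g,E))$ is null.
\item If $\rho$ is cuspidal, then $H^*_c(O,\C(\n,E))$ is null.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{radius}.(i), we can choose $\eta$ such that every point over $X$ with $\lambda<2\eta$ lies in a translate of $S(\epsilon)$. Then $S(\epsilon)\cap\{\lambda<2\eta\}$ is open. On each geometric fibre, it reduces the torsor of Lemma \ref{torsor} to an $N_m$-torsor over $T_C\cap\{\lambda<2\eta\}$. Put $O=S(\epsilon)\cap\{\lambda<\eta\}$ and $Z=S(\epsilon)\cap\{\lambda\leq\eta\}$. The number $\epsilon'$ exists by Lemma \ref{radius}.(i). We treat $Z$ and $O$ in parallel.

\emph{Step 1.} Let $N_m$ act trivially on $E$, and write $\nu_*$ for the resulting action on the relative de Rham complex $\mathcal{K}=\Omega^\bullet_{\Omega/X}\otimes\V_\rho^\vee\hot E$. We claim that $H^*_c(Z,\mathcal{K})$ is null.

Localization commutes with stalks and with $H^*_c$. By the Leray spectral sequence it is therefore enough to treat the fibre $Z_x$ over each $x\in X$. Let $\widetilde Z$ be its preimage in $\Omega_{\infty,C}$. This is a limit of Galois coverings of $Z_x$, with group $\O_D^\times\times\mathrm{Gal}(C/\H(x))$. By Proposition \ref{formal}, the module $H^*_c(Z_x,\mathcal{K})$ embeds in $\Hom_{\O_D^\times}(\rho,\HH_c(\widetilde Z))$. Applying the same proposition to the $N_m$-torsor, we see that $\HH_c(\widetilde Z)$ is a smooth representation of $N_m$ with invariants $\HH_c(T_C\cap\{\lambda\leq\eta\})$. These vanish by \eqref{halfline}, which proves the claim.

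For $O$ the invariants are $\HH_c(T_C)$. So $H^*_c(O,\mathcal{K})$ is null if $\rho$ is cuspidal.

\emph{Step 2.} We restore the action on $E$ by a gauge transformation. The standard basis of $\n$ acts on $\V_\rho^\vee\hot E$ by $x_i\partial_j+A_{ij}$, where $\partial_j=\partial/\partial y_j$ and the $A_{ij}$ are commuting operators on $E$ of norm at most $|p|^{-k}$. For large $m$, the series $\exp(\sum_jy_jA_{1j})$ converges near $S(\epsilon)$. Put $B_{ij}=A_{ij}-x_iA_{1j}$, so that $B_{1j}=0$. Conjugation by this series turns $x_i\partial_j+A_{ij}$ into $x_i\partial_j+B_{ij}$. It turns the action of $\nu\in N_m$ into
\[
\exp\Bigl(\sum\nu_{ij}B_{ij}\Bigr)\circ\nu_*.
\]
After an $\O(X)$-linear change of basis, the Chevalley--Eilenberg complex of $\n$ becomes the Koszul complex of the commuting operators $\partial_j$ and $B_{ij}$ with $i>1$. On this complex, the exponential above is homotopic to the identity. So on cohomology $\nu$ acts as $\nu_*$. The complex has a finite $\nu_*$-stable filtration whose graded pieces are sums of shifts of $\mathcal{K}$. By Step 1, its cohomology on $Z$ is null, and likewise on $O$ if $\rho$ is cuspidal.

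\emph{Step 3.} On the chart $z_1\neq0$, the bundle $\W^\vee\otimes\omega$ is $N$-equivariantly the trivial bundle on a unipotent representation of $N$. So Step 2 applies to $\C(\n,E)$ by d\'evissage, which proves (ii). The Hochschild--Serre filtration of $\C(\g,E)$ has graded pieces $\C(\n,E\otimes\wedge^i(\g/\n)^*)[-i]$. Since $N$ acts unipotently on $\g/\n$, part (i) follows as well.
\end{proof}

\section{Coadmissibility}
\begin{prop}\label{extension}
For every $k$ there is an $m$ such that each continuous $G_0$-equivariant map from $M$ to a Banach $A_k$-module $E$ extends continuously to $\F(\Omega_m)$.
\end{prop}
\begin{proof}
Write $\C=\C(\g,E)$. By \eqref{homclass}, such a map is a $G_0$-invariant class $\xi\in H^d_c(\Omega,\C)$. We show by induction on $a$ that $\xi$ comes from an invariant class on $\{z\in\Omega:\mu_a>\delta_a\}$, where $0<\delta_a<1$ depends only on $k$. The case $a=1$ is trivial, and the case $a=n$ proves the proposition by Lemma \ref{Serre}.

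Let $\delta=\delta_a$, $U=\{z\in\Omega:\mu_a>\delta\}$ and $X=\{x\in\Omega^{(a)}:\mu_a(x)>\delta\}$. Thus $|xu|>\delta\|x\|\,\|u\|$ for $x\in X$ and $0\neq u\in F^a$. If $\|y\|\leq\delta\|x\|$, then $(x,y)\in U$ if and only if $x\in X$. This is because every summand of $\O_F^n$ of rank $b+1$ contains a vector $(u,w)$ with $u$ primitive.

Take $m$ and $\epsilon$ as in Theorem \ref{vanishing}, with $|p|^m\leq\delta$ and $\epsilon\leq\delta|p|^m$. If $z\in U$ and $\mu_{a+1}(z)\leq\epsilon$, there is a summand $\Lambda$ of rank $b$ on which $|ze|\leq\epsilon\|z\|$. Its class modulo $p^m$ is unique. Indeed, we may assume that one such summand is $0\oplus\O_F^b$, and then $|z(u,w)|\leq\epsilon\|z\|$ forces $\|u\|<\epsilon/\delta\leq|p|^m$. It follows that $U\cap\{\mu_{a+1}\leq\epsilon\}$ is the disjoint union of finitely many $G_0$-translates of $S(\epsilon)$, each closed in $U$. The same holds for $\epsilon'$.

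An invariant class in $H^d_c(U,\C)$ restricts to zero on $Z$ by Theorem \ref{vanishing}.(i). So it restricts to zero on $S(\epsilon')$ and on all its translates. It therefore comes from $U\cap\{\mu_{a+1}>\epsilon'\}$, and by Lemma \ref{smooth} we can average to make the lift invariant. Take $\delta_{a+1}=\epsilon'$.
\end{proof}

\begin{prop}\label{coadm}
The module $M$ is coadmissible over $D(G_0,K)$.
\end{prop}
\begin{proof}
Fix $k$. The functor $\Hom_{G_0}(\F(\Omega_m),-)$ on Banach $A_k$-modules is represented by a Banach quotient $Q^{(m)}$ of $A_k\hot_K\F(\Omega_m)$. Since $M$ is dense in $\F(\Omega_m)$, Proposition \ref{extension} shows that for large $m$ the module $Q^{(m)}$ represents $\Hom_{G_0}(M,-)$. Call it $M_k$.

The surjection $A_k\hot\F(\Omega_{m+1})\to M_k$ factors through $A_k\hot\F(\Omega_m)$, and restriction is a compact operator. So this surjection is a norm limit of $A_k$-linear maps with finitely generated image. Surjectivity is an open condition, hence $M_k$ is finitely generated. The universal property gives $A_k\otimes_{A_{k+1}}M_{k+1}=M_k$.

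Finally, $M\to M_k$ factors through some $\F(\Omega_m)$. Conversely, each $\F(\Omega_m)$ is a Banach $A_k$-module for large $k$, so $M\to\F(\Omega_m)$ factors through some $M_k$. All these maps have dense image, and therefore $M=\varprojlim M_k$.
\end{proof}

\section{Finite length}
\subsection{Laurent localization}
Let $\A$ be a $\varpi$-adically complete, torsionfree $\O_K$-algebra such that $\A/\varpi$ is commutative and finitely generated. Put $A=\A[1/p]$. Let $S\subseteq\A$ be finite and $0\neq\epsilon\in\O_K$. We assume that
\[
[\A,\A]\subseteq\varpi\epsilon^{2|S|}\A.
\]

\begin{lem}\label{types}
To each finitely generated $A$-module $Q$ one can attach a set $\Typ(Q)$ of subsets of $S$ with the following properties.
\begin{enumerate}[(i)]
\item If $Q\neq0$, then $\Typ(Q)$ is non-empty.
\item If $Q'$ is a subquotient of $Q$, then $\Typ(Q')\subseteq\Typ(Q)$.
\item If $\Sigma\in\Typ(Q)$, there is a non-zero $A$-linear map from $Q$ to a Banach module $E$ on which $\A$ acts contractively, such that $\|s\|\leq|\epsilon|$ for $s\in S\setminus\Sigma$, while each $s\in\Sigma$ is invertible with $\|s^{-1}\|\leq|\epsilon|^{-1}$.
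\end{enumerate}
\end{lem}
\begin{proof}
Order $S$ and put $f_\Sigma=\epsilon^{|S\setminus\Sigma|}\prod_{s\in\Sigma}s$ for $\Sigma\subseteq S$. The left ideal $I$ generated by these elements contains $\epsilon^{|S|}$, so $[\A,\A]\subseteq\varpi I^2$. Hence $I$ is two-sided, and the Rees algebra $\B=\bigoplus_jI^j$ is commutative and finitely generated modulo $\varpi$.

Choose a finitely generated lattice $Q^\circ$ and put $\Q=\bigoplus_jI^jQ^\circ$. Let $\Sigma\in\Typ(Q)$ if $f_\Sigma$, placed in degree $1$, is not nilpotent on $\Q/\varpi$. Equivalently, no power of it maps $\Q$ into $\varpi\Q$. This condition is unchanged if $\Q$ is replaced by a commensurable graded $\B$-module, so it is independent of $Q^\circ$.

If all $f_\Sigma$ are nilpotent on $\Q/\varpi$, then $I^jQ^\circ=\varpi I^jQ^\circ$ for large $j$. So $Q=0$ by Nakayama's lemma, which proves (i).

Part (ii) is clear for quotients. For $Q'\subseteq Q$, put $\Q'=\bigoplus_j(I^jQ^\circ\cap Q')$. Then $\Q'/\varpi$ embeds in $\Q/\varpi$. It is thus finitely generated, and so is $\Q'$, by Nakayama's lemma in each degree. Hence $\Q'$ is commensurable with $\bigoplus_jI^j(Q^\circ\cap Q')$, and (ii) follows.

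For (iii), write $f=f_\Sigma$. Since $\ad(f)$ is nilpotent on $\B/\varpi^i$, a high $p$-power of $f\in\B_1$ is central there. So we can invert it and form
\[
E^\circ=\varprojlim_i\bigl((\Q/\varpi^i)[f^{-1}]\bigr)_0,\qquad E=E^\circ[1/p].
\]
The module $E^\circ$ is torsionfree. The map $Q^\circ\to E^\circ/\varpi$ is non-zero, because $\Q$ is generated in degree $0$ and $f$ is not nilpotent. By construction $f\in\A$ is invertible on $E$, and $f^{-1}g$ and $gf^{-1}$ are contractive for all $g\in I$.

If $s\notin\Sigma$, then $fs/\epsilon\in I$, so $\|s\|\leq|\epsilon|$. If $s\in\Sigma$, write $f_{\Sigma\setminus\{s\}}=\epsilon g$. Both $gs$ and $sg$ are congruent to $f$ modulo $\varpi I$, and $\|f^{-1}g\|\leq|\epsilon|^{-1}$. So $s$ is invertible with $\|s^{-1}\|\leq|\epsilon|^{-1}$.
\end{proof}

\subsection{Bounded depth}
The next result says that $M$ is microlocally supported near the nilradicals of rational Borel subalgebras.

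\begin{prop}\label{unstable}
There is an integer $k_0$ with the following property. Let $l\geq k_0$, and let $E$ be an analytic representation of $H_l$ acting by isometries. Suppose that every $F$-rational Borel subgroup of $\SL_n$ contains some $h\in H_l$ such that $h-1$ is invertible on $E$ with $\|(h-1)^{-1}\|\leq|p|^{-2}$. Then $\Hom_{H_l}(M,E)=0$.
\end{prop}
\begin{proof}
By \eqref{homclass}, we must show that $H^d_c(\Omega,\C(\g,E))$ has no non-zero $H_l$-invariants. We compute this group with the locally finite covering of $\Omega$ by the translates $\Omega_1g$, which are indexed by the vertices of the building. Filtering by \v{C}ech degree gives a spectral sequence whose first page is
\[
\bigoplus_\sigma H^*(\g,\L(U_\sigma)\hot E).
\]
Here $\sigma$ runs through tuples of vertices and $U_\sigma$ is the corresponding intersection. This page is a smooth representation by Lemma \ref{smooth}. So it suffices to find, for each $\sigma$, an element of $H_l$ which fixes $\sigma$ and has no non-zero fixed vector in its summand.

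Only finitely many $\sigma$ with $U_\sigma\neq\emptyset$ begin with the standard vertex. Choose $k_0\geq3$ such that $H_{k_0}$ fixes all of these and acts on each corresponding $\L(U_\sigma)$ with $\|h-1\|\leq|p|^3$.

Now let $\sigma$ begin with the vertex of $\Omega_1g$. By the Cartan decomposition, we may take $g=tg_0$ with $t$ diagonal and $g_0\in\GL_n(\O_F)$. There is a Borel subgroup $B$ containing the diagonal torus such that $t(B\cap H_l)t^{-1}\subseteq H_l$. Choose $h\in g_0^{-1}Bg_0\cap H_l$ as in the hypothesis. Then $ghg^{-1}\in H_l$. So $h$ fixes $\sigma$, and $\|h-1\|\leq|p|^3$ on $\L(U_\sigma)$ for the transported norm. The same bound holds on $\wedge^\bullet\g^*$.

Therefore $h-1$, acting on $\wedge^\bullet\g^*\otimes\L(U_\sigma)\hot E$, differs by an operator of norm at most $|p|^3$ from an operator whose inverse has norm at most $|p|^{-2}$. So it is invertible on the complex, and hence on its cohomology.
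\end{proof}

\begin{proof}[Proof of Theorem \ref{depth}]
Let $P$ be a closed $G$-subquotient of $M$. We show that $P_k\neq0$ implies $P_{k-1}\neq0$ for all $k$ larger than a bound independent of $P$. This proves the theorem, since $P=\varprojlim P_k$.

Put $\A=\sum_{h\in H_{k-n}}U_k^\circ h\subseteq A_k$. For large $k$, this algebra is commutative modulo $p^{k-2n}$. Indeed, $[U_k^\circ,U_k^\circ]\subseteq p^kU_k^\circ$, the group $H_{k-n}$ acts trivially on $U_k^\circ/p^{k-n}$, and its commutators lie in $H_{2k-2n}\subseteq1+p^{k-2n}U_k^\circ$.

Let $S$ consist of the elements $h-1$, where $h$ runs through representatives of $H_{k-n}/H_{k+3}$, and let $\epsilon=p^2$. The size of $S$ does not depend on $k$, so Lemma \ref{types} applies for large $k$. Choose $\Sigma\in\Typ(P_k)$. Call $h\in H_{k-n}$ large if its representative $h_0$ has $h_0-1\in\Sigma$, and small otherwise. Note that $h-h_0\in p^3\A$. So on any module $E$ as in Lemma \ref{types}.(iii), we have $\|h-1\|\leq|p|^2$ for small $h$, and $\|(h-1)^{-1}\|\leq|p|^{-2}$ for large $h$.

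Since $P_k$ is a subquotient of $M_k$, we have $\Sigma\in\Typ(M_k)$. This gives a non-zero $H_{k-n}$-equivariant map from $M$ to such a module $E$. By Proposition \ref{unstable}, there is a rational Borel subgroup $B$ containing no large element.

Now apply Lemma \ref{types}.(iii) to $P_k$. We obtain a non-zero continuous $H_{k-n}$-equivariant map $\phi:P\to E$, where $\|h-1\|\leq|p|^2$ on $E$ for all $h\in B\cap H_{k-n}$. Conjugating by $G_0$, we may assume that $B$ is upper triangular. Let $\mathfrak b_0=\g_0\cap\mathrm{Lie}\,B$. For $\x\in p^{k-n}\mathfrak b_0$ and $h=\exp\x$, the series $\log h$ converges on $E$. It agrees with the action of $\x$, because this holds after raising $h$ to a high $p$-power. So $p^{k-n}\mathfrak b_0$ acts contractively, and $B\cap H_{k-n}$ acts by the exponential series.

Let $t=\mathrm{diag}(1,p,\dots,p^{n-1})\in G$. Then
\[
t(p^{k-1}\g_0)t^{-1}\subseteq p^k\g_0+p^{k-n}\mathfrak b_0 .
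\]
So twisting by $t$ makes $E$ a Banach $U_{k-1}$-module. The twisted action of $H_{k-1+c_p}$ is given by the exponential series, as one checks on its upper triangular and lower unipotent subgroups, which generate it. The map $v\mapsto\phi(tv)$ is non-zero and equivariant for this action. Hence $P_{k-1}\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main1}}
Coadmissibility is Proposition \ref{coadm}. By Proposition \ref{upper}, we have $\dim M_k\leq d$ for all $k$. If $M\neq0$, then $M_k$ is infinite-dimensional for large $k$, since it maps densely to $\F(\Omega_1)$. So $\dim M=d$ by Theorem \ref{Bernstein}.

Let $k=k_1$ be as in Theorem \ref{depth}. A strict inclusion of closed $G$-submodules of $M$ induces a strict inclusion of submodules of $M_k$. As $M_k$ is Noetherian, the ascending chain condition holds.

Suppose that $M^1\supsetneq M^2\supsetneq\dots$ is an infinite descending chain, with successive quotients $P^i$. If $P^i_k$ is infinite-dimensional, then $P^i_{k+1}$ has dimension $d$ by Theorem \ref{Bernstein}, and so has positive multiplicity. The multiplicity of $M_{k+1}$ is finite. After discarding finitely many terms, we may thus assume that every $P_k^i$ is finite-dimensional and non-zero.

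There is at most one finite-dimensional simple $\g$-module with the infinitesimal character of $M$. Let $I\subseteq U(\g)\otimes_FK$ be its annihilator, or the unit ideal if there is none. By Weyl's theorem, $I$ kills each $M^1_k/M^i_k$. These modules have unbounded dimension over $K$, and they are all quotients of $M^1_k/\overline{IM^1_k}$. But this last space is finite-dimensional, because it contains a dense finitely generated module over $(U(\g)\otimes_FK)/I$. This contradiction proves the descending chain condition, and with it finite length.\qed

\section{Irreducibility}
In this section $\W=\O$, so $M=M(\rho)$ has trivial infinitesimal character.

\subsection{Localization and the socle}
We use two results from the literature. The first is Taylor's theorem \cite[Theorem A]{Taylor}: the functor $\rho\mapsto\V_\rho$ is fully faithful, and every $G$-equivariant subconnection of $\V_\rho$ comes from a subrepresentation of $\rho$.

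The second is Ardakov's localization theorem \cite[sections 6.4 and 6.5]{Ardakov}. Let $\mathrm{Fl}$ be the analytic flag variety. There is an exact equivalence $\Loc$ from coadmissible $D(G_0,K)$-modules with trivial infinitesimal character to coadmissible $G_0$-equivariant $\mathcal{D}$-modules on $\mathrm{Fl}$. For a sufficiently small affinoid $U$ and a sufficiently small open subgroup $H$, the space $\Loc(P)(U)$ is the completed base change of $P$ to the completed skew group algebra of $\mathcal{D}(U)$ and $H$. In particular, it is an inverse limit of Banach $\O(U)$-modules which are analytic representations of $H$, and $P$ generates a dense $\mathcal{D}(U)$-submodule.

We say that a sheaf on $\mathrm{Fl}$ vanishes over an open subset of $\PP^d$ if it vanishes on all affinoids mapping into that subset. Note that $\Loc(M)$ does not vanish over $\Omega$ if $\rho\neq0$. Indeed, it maps non-trivially to the pullback of $\V_\rho$.

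\begin{lem}\label{linear}
Let $U\subseteq\mathrm{Fl}$ be an affinoid on which the rational linear form $ze$ does not vanish. Every $\g$-linear map from $M$ to a $\mathcal{D}(U)$-module is linear over $K[z_1/ze,\dots,z_n/ze]$.
\end{lem}
\begin{proof}
All ratios of rational linear forms are units on $\Omega$. So there is a quasi-coherent $\mathcal{D}$-module $\mathcal{M}$ on the scheme $\PP^d$ whose sections over the complement of any rational hyperplane are $M$. Its pullback to the algebraic flag variety has global sections $M$. By \cite{BB}, this pullback is the algebraic localization of $M$. So the given map is induced by a morphism of $\mathcal{D}$-modules out of the pullback of $\mathcal{M}$. Taking sections over $ze\neq0$ gives the claim.
\end{proof}

\begin{lem}\label{interior}
Let $M'\subseteq M(\rho)$ be a closed $G$-submodule which is not contained in $M(\rho')$ for any proper subrepresentation $\rho'$ of $\rho$. Then $\Loc(M(\rho)/M')$ vanishes over $\Omega$.
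\end{lem}
\begin{proof}
The closure of $\O(\Omega)M'$ is the space of sections of a $G$-equivariant subconnection of $\V_\rho$. By Taylor's theorem it is all of $M$. Let $U$ be a small affinoid over $\Omega$. By Lemma \ref{linear} and continuity, the map $M\to\Loc(M/M')(U)$ is $\O(\Omega)$-linear. It kills $M'$, so it is zero, and therefore its target is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}.(i)]
By Theorem \ref{Main1}, the socle is non-zero. If $M'$ and $M''$ were distinct simple submodules, then $M$ would embed in $M/M'\oplus M/M''$. By Lemma \ref{interior}, $\Loc(M)$ would then vanish over $\Omega$, which is false.

Suppose that $\rho$ and $\rho'$ are non-isomorphic and that the two socles are isomorphic. The graph $M'\subseteq M(\rho\oplus\rho')$ of an isomorphism satisfies the hypothesis of Lemma \ref{interior}. But $M(\rho)$ embeds in $M(\rho\oplus\rho')/M'$, which gives the same contradiction.
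\end{proof}

\subsection{Cuspidal representations}
\begin{thm}\label{cuspsimple}
If $\rho$ is irreducible and cuspidal, then $M(\rho)$ is simple.
\end{thm}
\begin{proof}
Let $M'\neq0$ be a closed $G$-submodule and $\P=\Loc(M/M')$. We show by descending induction on $a$ that $\P$ vanishes over $\{\mu_a>0\}\subseteq\PP^d$. The case $a=n$ is Lemma \ref{interior}, and the case $a=1$ gives $M'=M$.

Assume the claim for $a+1$. By $G_0$-equivariance, it suffices to prove vanishing near a point $(x_0,0)$ with $x_0\in\Omega^{(a)}$. The values $|x_0u|$ for $0\neq u\in F^a$ form a discrete subset of $(0,\infty)$. Choose $r<r'$ in $|K^\times|^{\mathbb{Q}}$ such that $[r,r']$ misses this set. Put $\Lambda=\{u\in F^a:|x_0u|<r\}$ and
\[
X=\{x\in\Omega^{(a)}:\ |xu|<r\text{ for }u\in\Lambda,\ |xu|>r'\text{ for }u\notin\Lambda\}.
\]
This is a relatively compact open set, cut out by finitely many of these inequalities. Let $X_0\subseteq X$ be an affinoid neighbourhood of $x_0$, and put
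\[
W_j=X_0\times\{\|y\|\leq|\pi|^jr\},\qquad W_j'=X\times\{\|y\|<|\pi|^jr'\}.
\]
Both sets have stabilizer $(\pi^j\Lambda)^b$ in $N$, and distinct translates of $W_j'$ are disjoint. The set $W_j'\cap\Omega$ is defined by strict inequalities on global functions. So it is Stein, and $M$ is dense in $\F(W_j'\cap\Omega)$.

Let $U\subseteq\mathrm{Fl}$ be a small affinoid over $X_0\times\mathbb{A}^b$. Let $E$ be one of the Banach completions of $\P(U)$, a $U_k$-module for some $k$. We must show that the map $\phi:M\to E$ is zero. Choose $m$, $\epsilon'$ and $O$ as in Theorem \ref{vanishing}, with $m$ so large that $\phi$ is $N_m$-equivariant. Then choose $j$ so large that $W_j'\cap\Omega\subseteq S(\epsilon')$ and $(\pi^j\Lambda)^b\subseteq N_m$.

Inside $X_0\times\mathbb{A}^b$, the locus $\mu_{a+1}=0$ is the union of the $N$-translates of $\{y=0\}$. The translates of $W_j$ form a neighbourhood of it, and $\P$ vanishes away from it. The sheaf property therefore gives a topological isomorphism
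\[
\P(U)=\prod_\nu\P(U_\nu),
\]
where $\nu$ runs through $N/(\pi^j\Lambda)^b$ and $U_\nu$ is the part of $U$ over $W_j\nu$. Only finitely many $U_\nu$ are non-empty. So $\phi=\sum\phi_\nu$, where the $\phi_\nu$ are $\g$-linear and are permuted by $N_m$.

Each $\phi_\nu$ factors through a map $\psi$ from $M$ to a Banach $\O(W_j\nu)$-module. By Lemma \ref{linear}, $\psi$ is linear over $K[x,y]$, and it is bounded for the norm of some $\F(\Omega_l)$. So it extends to $\O(W_j\nu)\hot_{K[x,y]}\F(\Omega_l)=\F(W_j\nu\cap\Omega_l)$. In particular, $\phi_\nu$ extends continuously to $\F(W_j'\nu\cap\Omega)$.

Let $W''=W_j'N_m\cap\Omega$, a finite disjoint union of Stein spaces contained in $O$. The maps $\phi_\nu$ with $\nu\in N_m$ combine to an $N_m$-equivariant and $\n$-linear map $\F(W'')\to E$. By \eqref{homclass}, this is an invariant class in $H^d_c(W'',\C(\n,E))$. Its image in $H^d_c(O,\C(\n,E))$ vanishes by Theorem \ref{vanishing}.(ii). Hence so does its image in $H^d_c(\Omega,\C(\n,E))$, which is $\sum_{\nu\in N_m}\phi_\nu$.

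The same argument applies to every other coset of $N_m$, after precomposing with an element of $N$. Thus $\phi=0$.
\end{proof}

\subsection{The cases $n=2$ and $n=3$}
Recall that the group $\SL_1(D)$ of elements of reduced norm $1$ is the commutator subgroup of $D^\times$. We say that it acts unipotently on a module if there is a finite stable filtration with trivial action on the graded pieces.

\begin{lem}\label{unipotent}
If $n\leq3$, then $\SL_1(D)$ acts unipotently on $\HH_c(T_C)$.
\end{lem}
\begin{proof}
As $E$ is a direct summand of the square-zero extension $K\oplus E$, we may assume that $E$ is a commutative Banach algebra. The perfectoid open polydisc $\DD^r_C$ is a limit of fibres of open polydiscs over the \'etale neighbourhoods $X'$ of the geometric point $C$, along the $p$th power maps. By Proposition \ref{formal}, $\HH_c(\DD^r_C)$ is concentrated in degree $2r$, where it is free of rank one over the commutative ring $\varinjlim\O(X')\hot E$. So whenever $D^\times$ acts on $\DD^r_C$ over $C$, its commutator subgroup acts trivially on $\HH_c(\DD^r_C)$.

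Unipotence is preserved by products with profinite sets on which $\SL_1(D)$ acts trivially. It also passes from a space and a stable closed subset to the open complement. It thus suffices to build $T$ from polydiscs in this way.

Suppose that $b=1$. The bundle of maps $\O(-1/a)\to\O(-1/n)$ is $\O(1/(an))$, so its sections form a copy of $\DD$. A non-zero map is injective, because its image has negative degree and slope at least $-1/a$. Its cokernel has rank $1$ and degree $0$. The torsionfree quotient of the cokernel has non-negative degree, so the cokernel is a line bundle of degree $0$. The determinant fixes its trivialization up to $\O_F^\times$. Hence $T\cong\O_F^\times\times(\DD\setminus0)$, equivariantly for $\SL_1(D)$.

The remaining case is $(a,b)=(1,2)$. Here the determinant gives $T\cong\O_F^\times\times T_0$. The image of a map $\O(-1/3)\to\O^2$ has slopes both non-negative and non-positive, so it is $\O\otimes V$ for a subspace $V\subseteq F^2$. Hence $T_0$ is the complement in $\DD^2\setminus0$ of a closed copy of $\PP^1(F)\times(\DD\setminus0)$.
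\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}.(ii)]
If $\dim\rho>1$, then $\rho$ has no non-zero $\SL_1(D)$-invariants, and $\SL_1(D)$ acts on it through a finite group. So $\rho$ is cuspidal by Lemma \ref{unipotent}, and $M(\rho)$ is simple by Theorem \ref{cuspsimple}.

If $\dim\rho=1$, then $\rho$ factors through the reduced norm. Via $\det\iota$, the torsor $\widetilde\Omega/\SL_1(D)$ is pulled back from the base field. So the horizontal sections of $\V_\rho$ form a one-dimensional submodule of $M(\rho)$.
\end{proof}

\appendix
\section{Bernstein's inequality for coadmissible modules}
Both estimates in this appendix compare the norms at two different radii. We use the following observation. Let $\A$ be $U_k^\circ$ or $\O_K\langle g_1,\dots,g_s\rangle$. Let $Q^\circ$ be a torsionfree $\A$-module with generators $v_1,\dots,v_r$, whose reduction has Krull dimension $\delta$. Among the products of an ordered monomial with some $v_j$, choose a basis of $Q^\circ/\varpi$, taking monomials of lower degree first. These elements form an orthonormal basis of $Q^\circ[1/p]$. The number of them of degree at most $i$ is a Hilbert function, so it lies between two constant multiples of $i^\delta$.

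Below, $C$ denotes various constants independent of $i$.

\begin{prop}\label{upper}
We have $\dim M_k\leq d$ for all $k$.
\end{prop}
\begin{proof}
Let $\delta=\dim M_k$, and choose generators of $M_k$ in the image of $M$. Let $m$ be such that $M\to M_k$ extends to $\F(\Omega_m)$. The basis elements of degree at most $i$ form an orthonormal family in $M_k$ of size at least $C^{-1}i^\delta$. They are images of elements of $\F(\Omega_{m+1})$ of norm at most $C^i$, because $\g$ acts boundedly there.

The algebra $\O(\Omega_{m+1})$ has topological generators of spectral norm at most $|\pi|$ on $\Omega_m$. Apply the observation to $\F(\Omega_{m+1})$, whose reduction has dimension at most $d$. The basis elements of degree greater than $j$ have norm at most $C|\pi|^j$ in $M_k$, and the others span a space of dimension $O(j^d)$. Taking $j$ to be a large multiple of $i$, we find that our orthonormal family lies at distance less than $1$ from a subspace of dimension $O(i^d)$. Hence $\delta\leq d$.
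\end{proof}

The next result is a coadmissible form of \cite[Theorem 9.10]{AW1} for $\mathfrak{sl}_n$, with no restriction on $p$. The proof is a quantitative version of Joseph's proof of Bernstein's inequality, applied to the Weyl algebra of \cite{Joseph}. For the related statement about completed Weyl algebras, see \cite[Corollary 7.4]{AW1} and \cite[Theorem A.1]{Bode}.

\begin{thm}\label{Bernstein}
Let $P$ be a coadmissible $D(G_0,K)$-module. If $P_k$ is infinite-dimensional over $K$, then $\dim P_{k+1}\geq d$.
\end{thm}
\begin{proof}
Let $E_{ij}$ be the matrix units and $e=E_{1n}$. The $\GL_n(\O_F)$-conjugates of $e$ span $\g_0$. Since the reduction of $P_k$ is infinite-dimensional, we may assume after conjugation that $f=p^ke$ is not nilpotent on it. The construction in Lemma \ref{types}, with $S=\{f\}$ and $\epsilon=1$, gives a non-zero map from $P_k$ to a Banach $U_k$-module $E$ on which $f$ is an invertible isometry. Let $E^\circ$ be its unit ball, and let $v\in E$ be an element of norm $1$ in the image of $P_{k+1}$.

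For $1<j<n$ put $a_j=E_{1j}$ and $b_j=e^{-1}E_{jn}$. Put
\[
a_1=e,\qquad b_1=-e^{-1}\Bigl(E_{11}-\tfrac1nI_n+\sum_{1<j<n}b_ja_j\Bigr),
\]
where $E_{11}-\frac1nI_n\in\g$. These $2d$ operators on $E$ satisfy the relations of the Weyl algebra, with $[a_i,b_j]=\delta_{ij}$. Multiply them all by a power $p^c$, $c\geq0$, so that they become contractive. Let $F_i$ be the $\O_K$-span of the products of at most $i$ of the rescaled generators in the abstract Weyl algebra. It is free on the ordered monomials, so its rank is at least $C^{-1}i^{2d}$.

Let $\delta=\dim P_{k+1}$ and fix an integer $R\geq1$. The basis elements of $P_{k+1}$ of degree greater than $j$ have norm at most $C|p|^j$ in $E$. Moreover, clearing denominators gives $F_iv\subseteq p^{-Ci}f^{-2i}U_{k+1}^\circ v$. It follows that the images $L$ of $F_iv$ and $L'$ of $F_{2i}v$ in $E^\circ/p^{Ri}$ are each generated by $O(i^\delta)$ elements. So the target of the action map
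\[
F_i\to\Hom_{\O_K}(L,L')
\]
has length $O(i^{2\delta+1})$.

Let $w=\sum c_\alpha w^\alpha$ be a non-zero element of the kernel, written in ordered monomials. Every iterated commutator of $w$ with at most $i$ generators maps $v$ into $p^{Ri}E^\circ$. Among the indices with $|c_\beta|$ maximal, choose $\beta$ of largest degree. A suitable iterated commutator of length $|\beta|$ equals $\pm p^{2c|\beta|}\beta!\,c_\beta(1+w')$, where $w'$ has norm less than $1$ on $E$. Hence $|p^{2c|\beta|}\beta!\,c_\beta|\leq|p|^{Ri}$. So the kernel lies in $p^{(R-2c-1)i}F_i$.

For $R=2c+2$, the image of the action map thus has length at least $C^{-1}i^{2d+1}$. Comparing the two estimates gives $\delta\geq d$.
\end{proof}

\end{document}
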